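\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\renewcommand{\Re}{\operatorname{Re}}
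\renewcommand{\Im}{\operatorname{Im}}

\title[Gaussian measures and NLS on compact manifolds]
{Quasi-invariance and singularity of Gaussian measures for the nonlinear Schr\"odinger equation on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nonlinear Schr\"odinger equation with an odd power nonlinearity on an arbitrary closed Riemannian manifold of dimension $d\geq 2$, with Gaussian data of covariance $(1-\Delta)^{-s}$. For every $s$ covered by the Cauchy theory of Burq--G\'erard--Tzvetkov, we prove that the Gaussian measure is quasi-invariant if and only if $d\leq 3$. When $d\geq4$, it is transported to a singular measure at all but countably many times. This extends results of Sun--Tzvetkov, Tolomeo--Visciglia and Coe from flat tori to all closed manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
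A Gaussian measure is quasi-invariant under a flow if the flow preserves its null sets. Every almost sure property of the data then holds for the solution at any given time. For Hamiltonian PDE's, the study of this question away from the Gibbs equilibrium began with \cite{Tz}. Many one-dimensional Schr\"odinger type models are now understood, see e.g. \cite{DT,FT,OST,OT,PTV}.

For the nonlinear Schr\"odinger equation (NLS) in higher dimensions, the first result is due to Sun and Tzvetkov \cite{ST}. They proved quasi-invariance of the measure with covariance $(1-\Delta)^{-s}$ on $\T^3$, for $s\geq10$. The case of $\T^2$ with $s>2$ was then settled by Tolomeo--Visciglia \cite{TV} and by Sun--Tzvetkov \cite{ST2}. Very recently, Coe \cite{Coe} proved singularity results for fractional NLS in high dimensions, which show that the restriction on the dimension in \cite{ST} is sharp.

These results belong to the flat periodic setting, where a product of eigenfunctions is an eigenfunction and resonances can be counted on a lattice. On a general manifold there is no conservation of momentum, the eigenvalues are unknown, the eigenfunctions may concentrate, and a wave of frequency $L$ is only known to disperse for times of order $L^{-1}$. Burq, G\'erard and Tzvetkov \cite{BGT} showed that NLS nevertheless has a good Cauchy theory on every closed manifold. To our knowledge, it was not known for any $s$ whether their flow preserves Gaussian null sets in this generality. (For linear transport equations on manifolds, see \cite{dSL}.)

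We answer this question in the whole range of \cite{BGT}. The answer depends on the dimension and not on the metric. Our starting point is the key idea of \cite{ST}. After a normal form reduction in the spirit of \cite{OST,OT}, the worst term in the derivative of the modified energy pairs two high frequencies from different generations, and its main part cancels because it is the imaginary part of a real number. We show that this cancellation does not depend on the lattice. It comes from the fact that a matrix element of a multiplication operator is paired with its own complex conjugate (see Section~\ref{s:pairing}).

Two further ideas are needed. First, we average over the semiclassical time $L^{-1}$, so that the dispersive estimate of \cite{BGT} can replace lattice point counting. Second, we give a new way of passing from energy estimates to quasi-invariance. The arguments of \cite{PTV,ST,TV,Tz} need exponential integrability of the derivative of the energy, or of its time integral. We only need $L^2$ bounds with a small power gain. The remaining information comes from the analyticity of the flow in the coupling constant, through the Remez inequality (see Section~\ref{s:soft}).

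\subsection{Main results}
Let $\M$ be a smooth, compact, connected Riemannian manifold without boundary, of dimension $d\geq2$. For an integer $m\geq1$ and $z=\pm1$, consider
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=z|u|^{2m}u,\qquad (t,x)\in\R\times\M.
\end{equation}
By \cite{BGT}, this equation is locally well-posed in $H^\sigma(\M)$ for $\sigma>\frac d2-\frac1{2m}$, and higher regularity is propagated.

Let $(e_j)_{j\geq0}$ be an orthonormal basis of real eigenfunctions, with $(1-\Delta)e_j=\lambda_j^2e_j$ and $1=\lambda_0<\lambda_1\leq\cdots$. The measure $\mu_s$ is the law of
\begin{equation}\label{data}
\sum_{j\geq0}\lambda_j^{-s}g_je_j,
\end{equation}
where the $g_j$ are independent standard complex Gaussians, $\E|g_j|^2=1$. It is carried by $H^\sigma$ exactly when $\sigma<\alpha:=s-\frac d2$. The theory of \cite{BGT} therefore applies to \eqref{data} when
\begin{equation}\label{range}
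s>d-\frac1{2m}.
\end{equation}
We assume \eqref{range} throughout, and fix any $\sigma$ with $\max(\frac d2-\frac1{2m},\alpha-\frac14)<\sigma<\alpha$. Let $\cO_t\subset H^\sigma$ be the open set of data whose solution exists between the times $0$ and $t$. The flow $\Phi(t)$ is a homeomorphism from $\cO_t$ onto $\cO_{-t}$, and we set
\[
\mu_s^t:=\Phi(t)_*(\mathbf 1_{\cO_t}\mu_s).
\]

\begin{thm}\label{thm:qi}
Assume that $d\in\{2,3\}$ and $s>d-\frac1{2m}$. Then for every $t\in\R$,
\[
\mu_s^t\ll\mathbf 1_{\cO_{-t}}\mu_s\ll\mu_s^t .
\]
\end{thm}

\begin{thm}\label{thm:sing}
Assume that $d\geq4$ and $s>d-\frac1{2m}$. Then $\mu_s^t$ and $\mu_s$ are mutually singular for all $t$ outside a countable set.
\end{thm}

No assumption is made on the metric or on the sign of the nonlinearity. Theorem~\ref{thm:qi} is qualitative: unlike \cite{ST2,TV}, it gives no $L^p$ bound on the density. We do not claim that \eqref{range} is optimal on a given manifold. We also do not know whether the exceptional set in Theorem~\ref{thm:sing} is reduced to $\{0\}$.

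\subsection{Applications}
For $z=1$ the flow is global in $H^\sigma$, $\sigma>1$, when $d=2$, and when $d=3$, $m=1$ \cite[Theorems 2 and 3]{BGT}. The same holds for the energy-critical equation $m=2$ on the round sphere $\mathbb S^3$ \cite{PTW}. Theorem~\ref{thm:qi} thus gives the following statement.

\begin{cor}\label{cor:global}
Let $z=1$. The measure $\mu_s$ is quasi-invariant under the global flow of \eqref{NLS} in each of the following cases:
\begin{itemize}
\item[(i)] $\M$ is any closed surface, $m\geq1$ and $s>2$;
\item[(ii)] $\M$ is any closed three-manifold, $m=1$ and $s>\frac52$;
\item[(iii)] $\M=\mathbb S^3$, $m=2$ and $s>\frac{11}4$.
\end{itemize}
\end{cor}

Cases (i) and (ii) contain all the measures $\mu_s$ carried by the energy space. The series \eqref{data} belongs almost surely to the H\"older spaces $C^\rho(\M)$, $\rho<s-\frac d2$. Hence so does the solution at each fixed time, which gains $\frac d2$ derivatives over the Sobolev embedding.

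In high dimensions we obtain an obstruction to invariant measures.

\begin{cor}\label{cor:inv}
Under the assumptions of Theorem~\ref{thm:sing}, every invariant probability measure carried by global $H^\sigma$ solutions of \eqref{NLS} is singular with respect to $\mu_s$.
\end{cor}

The paper is organized as follows. Section~\ref{s:energy} states the energy estimate, and Section~\ref{s:soft} deduces Theorem~\ref{thm:qi} from it. Section~\ref{s:prelim} collects spectral and Gaussian tools. The modified energy is built in Section~\ref{s:decomp}. We estimate the first generation in Section~\ref{s:first}, the pairings between generations in Section~\ref{s:pairing}, and the other terms in Section~\ref{s:rest}. Theorem~\ref{thm:sing} and Corollary~\ref{cor:inv} are proved in Section~\ref{s:sing}. The appendix contains the approximation theory.

\section{The modified energy}\label{s:energy}

\subsection{A truncated system}
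We write
\[
P=1-\Delta,\quad \omega_j=\lambda_j^2,\quad U(t)=\e^{-itP},\quad F(u)=|u|^{2m}u,\quad u_j=\int_\M ue_j ,
\]
and $\|u\|_{H^s}^2=\sum\omega_j^s|u_j|^2$. We abbreviate $\mu=\mu_s$, $\mu^t=\mu_s^t$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\dd\mu)}$. We regard $g_j=\lambda_j^su_j$ as random variables on $(H^\sigma,\mu)$. Multiplying the solutions by $\e^{-it}$ does not change $\mu^t$, so we replace \eqref{NLS} by
\[
i\partial_tu=Pu+zF(u).
\]
It is important to let $z$ vary in $[-1,1]$. The corresponding flow is denoted by $\Phi^z(t)$.

Fix an even $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$. Set $S_N=\chi(\sqrt P/N)$, $\Pi_K=\mathbf 1_{\sqrt P\leq K}$ and $\Pi_K^\perp=1-\Pi_K$. The letters $N,N_i,L$ always denote dyadic integers. The truncated equation is
\begin{equation}\label{NLSN}
\partial_tu=-iPu+zX_N(u),\qquad X_N(u):=-iS_NF(S_Nu).
\end{equation}
On the range of $\Pi_N$ it is a Hamiltonian ODE which conserves the $L^2$ norm. On the range of $\Pi_N^\perp$ it is linear. Let $\Phi_N^z(t)$ be its global flow, and set
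\[
D_N(t,z,u):=\|\Pi_N\Phi^z_N(t)u\|_{H^s}^2-\|\Pi_Nu\|_{H^s}^2 .
\]
The Liouville theorem and the rotation invariance of the $g_j$ give $\int\varphi(\Phi_N^z(t)u)\,\e^{-D_N}\dd\mu=\int\varphi\,\dd\mu$ for Borel functions $\varphi\geq0$. In particular, for every $\Lambda$,
\begin{equation}\label{cov}
\int_{\{D_N(t,z,u)\leq\Lambda\}}\varphi(\Phi_N^z(t)u)\,\dd\mu(u)\leq\e^\Lambda\int\varphi\,\dd\mu .
\end{equation}

\subsection{Normal form reduction and the energy estimate}
By a polynomial in $\Pi_Lu$ we mean a polynomial in the variables $u_j,\overline u_j$, $\lambda_j\leq L$. For $\nu\in\{1,s\}$, set
\[
\cL_\nu G(u):=\frac{\dd}{\dd t}G(\e^{-itP^\nu}u)\Big|_{t=0}.
\]
This operator is skew-symmetric in $L^2(\dd\mu)$, and monomials are eigenfunctions. Hence, for polynomials of degree at most $n$ in $\Pi_Lu$,
\begin{equation}\label{Lnu}
\|\cL_\nu G\|_2\leq nL^{2\nu}\|G\|_2 .
\end{equation}
Let $h_N(u)=\frac1{m+1}\int_\M|S_Nu|^{2m+2}$ and $Q_N=\cL_sh_N$. Since $\dd h_N(u)v=2\Re\int S_NF(S_Nu)\overline v$, equation \eqref{NLSN} gives
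\[
\partial_tD_N(t,z,u)=-zQ_N(\Phi_N^z(t)u).
\]
We write $q_L:=Q_L-Q_{L/2}$. The main estimate of the paper is the following.

\begin{prop}[Energy estimate]\label{prop:energy}
Let $d\in\{2,3\}$, $m\geq1$ and $s>d-\frac12$. There exist $\epsilon>0$ and real polynomials $r_L,\widetilde q_L$ in $\Pi_Lu$, of degree at most $2m+2$, such that $q_L=\cL_1r_L+\widetilde q_L$ and
\[
\|r_L\|_2+\|\widetilde q_L\|_2+\sup_{N\geq L}\|\dd r_L\cdot X_N\|_2\lesssim L^{-\epsilon}.
\]
\end{prop}

For $N_*\leq N$, set $\cR_N=\sum_{N_*<L\leq N}r_L$ and $\mathcal S_N=\sum_{N_*<L\leq N}(\widetilde q_L-z\,\dd r_L\cdot X_N)$. The modified energy is $\|\Pi_Nu\|_{H^s}^2+z\cR_N(u)$. Along \eqref{NLSN} it satisfies
\begin{equation}\label{modE}
\frac{\dd}{\dd t}\Big(\|\Pi_Nu\|_{H^s}^2+z\cR_N(u)\Big)=-zQ_{N_*}(u)-z\mathcal S_N(u).
\end{equation}
As in \cite{ST}, we call $\widetilde q_L$ the first generation and $\dd r_L\cdot X_N$ the second generation.

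\section{From the energy estimate to quasi-invariance}\label{s:soft}

\subsection{Approximation and analyticity}
Let $\cB_R$ be the closed ball of radius $R$ in $H^\sigma$. The next statement is proved in the appendix.

\begin{prop}\label{prop:approx}
There is $\epsilon_1\in(0,1)$ with the following property. For every $R>0$ there exist $T=T(R)\in(0,1]$ and $C_R$ such that, for all $u\in\cB_R$, $t\in[0,T]$ and $N$:
\begin{itemize}
\item[(i)] for $z\in[-1,1]$, $\Phi^z(t)u$ is defined and $\|\Phi_N^z(t)u-\Phi^z(t)u\|_{L^2}\leq C_RN^{-\epsilon_1}$;
\item[(ii)] $z\mapsto D_N(t,z,u)$ extends holomorphically to $\{|z|<2\}$, where $|D_N|\leq C_RN^{2s}$.
\end{itemize}
\end{prop}

In this section we fix $R$ and $T=T(R)$, and implicit constants may depend on $R$. We set
\[
D_N^*(z,u)=\sup_{0\leq t\leq T}|D_N(t,z,u)|.
\]
We use the Wiener chaos estimate \cite[Chapter 5]{Ja}: for a polynomial $G$ of degree at most $n$ in Gaussian variables, possibly with values in a Hilbert space,
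\begin{equation}\label{hyper}
\|G\|_p\leq p^{n/2}\|G\|_2,\qquad p\geq2 .
\end{equation}

\subsection{Boundedness of the energy increments}
We first show that a weak bound on $D_N$ forces $D_{2N}$ to be very close to $D_N$.

\begin{lem}\label{lem:step}
There exists $\gamma>0$ such that the sets
\[
\mathcal N_N(z):=\Big\{u\in\cB_R:\ D_N^*(z,u)\leq N^\gamma,\ \sup_{0\leq t\leq T}|D_{2N}-D_N|(t,z,u)>N^{-\gamma}\Big\}
\]
satisfy $\mu(\mathcal N_N(z))\lesssim N^{-\gamma}$, uniformly in $z\in[-1,1]$.
\end{lem}

\begin{proof}
Let $\delta=\epsilon_1/(4s+2md)$, and choose $\gamma>0$ with $4\gamma\leq\epsilon_1$ and $(2m+3)\gamma\leq\delta\epsilon$. Set $\Lambda=2N^\gamma$. Let $t_*(u)$ be the first time in $[0,T]$ at which $|D_N|$ or $|D_{2N}|$ equals $\Lambda$, with $t_*=T$ if there is none. On $\mathcal N_N(z)$, either $t_*=T$ or $|D_{2N}(t_*)|=2N^\gamma$. In both cases $\sup_{t\leq t_*}|D_{2N}-D_N|\geq N^{-\gamma}$. By the Markov inequality it suffices to prove
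\begin{equation}\label{stepgoal}
\int_{\cB_R}\sup_{t\leq t_*}|D_{2N}-D_N|\,\dd\mu\lesssim N^{-2\gamma}.
\end{equation}
We integrate \eqref{modE} for both truncations $N'\in\{N,2N\}$, with the same $N_*$, the largest dyadic integer not exceeding $N^\delta$.

Since $\|S_{N_*}u\|_{L^\infty}\lesssim N_*^{d/2}\|u\|_{L^2}$, the function $Q_{N_*}$ has Lipschitz constant $O(N_*^{2s+md})$ on bounded sets of $L^2$. By Proposition~\ref{prop:approx}(i), the two contributions of $Q_{N_*}$ differ by $O(N^{-\epsilon_1/2})$, which is acceptable.

The other terms are estimated separately for each $N'$. Let $\cR=\cR_{N'}$, and let $\dot\cR=\cL_1\cR+z\,\dd\cR\cdot X_{N'}$ be its derivative along the flow. By Proposition~\ref{prop:energy}, \eqref{Lnu} and \eqref{hyper},
\[
\|\mathcal S_{N'}\|_\Lambda+\|\cR\|_\Lambda+N^{-2}\|\dot\cR\|_\Lambda\leq C\Lambda^{2m+1}N^{-\delta\epsilon}=:\beta_N\lesssim N^{-2\gamma}.
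\]
We have $D_{N'}(t)\leq\Lambda$ when $t\leq t_*$. Hence \eqref{cov} gives $\|\mathbf 1_{t\leq t_*}\mathcal S_{N'}\circ\Phi^z_{N'}(t)\|_\Lambda\leq\e\beta_N$ for every $t$, which controls the time integral of $\mathcal S_{N'}$. For the boundary term, we apply the fundamental theorem of calculus to $|\cR|^\Lambda$, and then \eqref{cov} and the H\"older inequality:
\[
\int\sup_{t\leq t_*}|\cR(\Phi^z_{N'}(t)u)|^\Lambda\dd\mu\leq\|\cR\|_\Lambda^\Lambda+\Lambda\e^\Lambda\|\cR\|_\Lambda^{\Lambda-1}\|\dot\cR\|_\Lambda\leq(1+\Lambda\e^\Lambda N^2)\beta_N^\Lambda .
\]
The $\Lambda$-th root of the right hand side is $O(\beta_N)$, because $N^{2/\Lambda}$ is bounded. This proves \eqref{stepgoal}.
\end{proof}

Lemma~\ref{lem:step} is an induction step, and the induction has no obvious starting point when $z=\pm1$. It does have one when $z$ is very small. We then use analyticity to increase $|z|$.

\begin{lem}\label{lem:bounded}
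For $\mu$-almost every $u\in\cB_R$, we have $\sup_ND_N^*(\pm1,u)<\infty$.
\end{lem}

\begin{proof}
Let $\cG_u=\{z\in[-1,1]:\sup_ND_N^*(z,u)<\infty\}$. The functions $D_N$ are continuous in $(t,z,u)$, so all the sets below are jointly measurable.

\smallskip\noindent\underline{Step 1: A gap.} By Lemma~\ref{lem:step} and the Borel--Cantelli lemma, for each $z$ and almost every $u\in\cB_R$,
\begin{equation}\label{gap}
D_N^*(z,u)\leq N^\gamma\ \text{ for all large }N\quad\Longrightarrow\quad z\in\cG_u .
\end{equation}
By the Fubini theorem, for almost every $u$ this implication holds at almost every $z$, and also at $z=\pm1$.

\smallskip\noindent\underline{Step 2: Small coupling.} Let $N_0$ be so large that $N_0^\gamma\geq2$ and $\sum_{N\geq N_0}N^{-\gamma}\leq1$. Since $D_{N_0}$ vanishes at $z=0$, Proposition~\ref{prop:approx}(ii) and the Schwarz lemma give an interval $I_0$ around $0$ such that $D_{N_0}^*\leq1$ on $I_0\times\cB_R$. If $z\in I_0$ and $u\in\cB_R\setminus\bigcup_{N\geq N_0}\mathcal N_N(z)$, then by induction $D_N^*(z,u)\leq2$ for all $N\geq N_0$. Hence
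\[
\mu\{u\in\cB_R:|\cG_u|=0\}\leq\frac1{|I_0|}\int_{I_0}\mu\{u\in\cB_R:z\notin\cG_u\}\,\dd z\lesssim N_0^{-\gamma}.
\]
Letting $N_0\to\infty$, we find that $|\cG_u|>0$ for almost every $u\in\cB_R$.

\smallskip\noindent\underline{Step 3: Propagation.} Fix $u$ satisfying the conclusions of Steps 1 and 2. We use the Remez inequality \cite[Theorem 5.1.1]{BE} in the following form. If $\mathsf p$ is a real polynomial of degree at most $n$, $I$ is an interval, $0<\zeta<1$, and $E\subset I$ satisfies $|E|\geq(1-\zeta)|I|$, then
\[
\sup_I|\mathsf p|\leq\Big(\frac{1+\sqrt\zeta}{1-\sqrt\zeta}\Big)^n\sup_E|\mathsf p| .
\]
Take $n=\lceil2s\log_2N\rceil$, and fix $\zeta=\zeta(s,\gamma)$ so small that the factor above is $O(N^{\gamma/2})$. By Proposition~\ref{prop:approx}(ii) and the Cauchy estimates, $D_N(t,\cdot,u)$ differs on $[-1,1]$ from its Taylor polynomial of degree $n$ by at most $C_RN^{2s}2^{-n}\leq C_R$.

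Call a closed interval $I\subset[-1,1]$ \emph{good} if $|\cG_u\cap I|>(1-\zeta)|I|$. If $I$ is good, then for some $\Lambda$ the set $E=\{z\in I:\sup_ND_N^*\leq\Lambda\}$ has measure at least $(1-\zeta)|I|$. Applying the Remez inequality to the Taylor polynomial, for each $t$, we get
\begin{equation}\label{remez}
\sup_{z\in I}D_N^*(z,u)\lesssim(1+\Lambda)N^{\gamma/2}.
\end{equation}
By \eqref{gap}, $\cG_u$ then has full measure in $I$. Thus every closed interval $I'$ with $I\subset I'\subset[-1,1]$ and $|I'|<|I|/(1-\zeta)$ is good. A good interval exists by the Lebesgue density theorem, so after finitely many enlargements we find that $[-1,1]$ is good. Now \eqref{remez} and \eqref{gap} at $z=\pm1$ conclude the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qi}]
Note that \eqref{range} implies $s>d-\frac12$. Let $z=\pm1$, $t\in[0,T]$ and $\Sigma_\Lambda=\{u\in\cB_R:\sup_ND_N^*(z,u)\leq\Lambda\}$. For $\varphi\geq0$ bounded and continuous on $L^2(\M)$, Proposition~\ref{prop:approx}(i) and \eqref{cov} give
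\[
\int_{\Sigma_\Lambda}\varphi(\Phi(t)u)\,\dd\mu=\lim_{N\to\infty}\int_{\Sigma_\Lambda}\varphi(\Phi_N^z(t)u)\,\dd\mu\leq\e^\Lambda\int\varphi\,\dd\mu .
\]
Borel subsets of $H^\sigma$ are Borel in $L^2$, so $\Phi(t)_*(\mathbf 1_{\Sigma_\Lambda}\mu)\leq\e^\Lambda\mu$. Lemma~\ref{lem:bounded} then gives $\Phi(t)_*(\mathbf 1_{\cB_R}\mu)\ll\mu$ for $0\leq t\leq T(R)$.

Now let $t>0$ be arbitrary and let $Z_0$ be a $\mu$-null Borel set. Given $R$, choose $k$ with $t/k\leq T(R)$. By induction, the sets $Z_{i+1}=\{u\in\cB_R:\Phi(t/k)u\in Z_i\}$ are null. The set $Z_k$ contains every $u\in\cO_t$ whose solution stays in $\cB_R$ on $[0,t]$ and ends in $Z_0$. Taking the union over integers $R$ gives $\mu^t(Z_0)=0$. Negative times follow by complex conjugation, which preserves $\mu$. Thus $\mu^t\ll\mathbf 1_{\cO_{-t}}\mu$ for all $t$.

Conversely, if $Z\subset\cO_{-t}$ and $\mu^t(Z)=0$, then $Z'=\Phi(-t)Z$ is $\mu$-null. Therefore $\mu(Z)=\mu^{-t}(Z')=0$.
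\end{proof}

\section{Preliminaries for the energy estimate}\label{s:prelim}

\subsection{Deterministic tools}
The geometry enters the energy estimate only through four known facts, valid in every dimension.

\begin{itemize}
\item[(M1)] \emph{Local Weyl law} \cite{Ho}. As $K\to\infty$, $K^{-d}\sum_{\lambda_j\leq K}e_j(x)^2$ converges uniformly in $x$ to a positive constant. In particular $\sum_{\lambda_j\leq K}e_j(x)^2\lesssim K^d$.
\item[(M2)] \emph{Functional calculus} (\cite[Section 2]{BGT}, \cite[Chapter 14]{Zw}). For $\varphi\in C_c^\infty(\R)$, $\varphi(N^{-2}P)$ is a semiclassical pseudodifferential operator of order $-\infty$ with parameter $N^{-1}$. Hence it is uniformly bounded on $L^\infty$, and its kernel on the diagonal satisfies $\|\sum_j\varphi(N^{-2}\omega_j)e_j^2\|_{C^k}\lesssim_kN^d$.
\item[(M3)] \emph{Dispersion} \cite[Lemma 2.5]{BGT}. For $\varphi\in C_c^\infty(\R)$ there is $t_0\in(0,1)$ such that the kernel of $U(t)\varphi(-N^{-2}\Delta)$ is $O(|t|^{-d/2})$ for $|t|\leq t_0/N$.
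\item[(M4)] \emph{Products.} For $\rho\geq0$, $\|fg\|_{H^\rho}\lesssim\|f\|_{H^\rho}\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_{H^\rho}$.
\end{itemize}

For a function $W$ on $\M$, we write $W_{jk}=\int_\M We_je_k$.

\begin{lem}\label{lem:matrix}
We have
\[
\sum_{\lambda_j,\lambda_k\leq L}|W_{jk}|^2\lesssim L^d\|W\|_{L^2}^2,\qquad
\sum_{\lambda_j,\lambda_k\leq L}(\omega_j-\omega_k)^2|W_{jk}|^2\lesssim L^{d+2}\|\nabla W\|_{L^2}^2 .
\]
\end{lem}

\begin{proof}
The first bound follows from the Bessel inequality in $j$ and (M1) in $k$. For the second, we have $(\omega_j-\omega_k)W_{jk}=\int\nabla W\cdot(e_k\nabla e_j-e_j\nabla e_k)$. The fields $\nabla e_j$ are orthogonal with norm at most $L$, so $\sum_j|\int e_k\nabla W\cdot\nabla e_j|^2\leq L^2\|e_k\nabla W\|_{L^2}^2$. We sum in $k$ by (M1). The other term is symmetric.
\end{proof}

Given signs $\iota_1,\dots,\iota_n$, indices $\vec j=(j_1,\dots,j_n)$ and a real function $c\in L^\infty(\M)$, set
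\[
\Omega_\nu(\vec j)=\sum_{i=1}^n\iota_i\omega_{j_i}^\nu,\qquad c(\vec j)=\int_\M c\,e_{j_1}\cdots e_{j_n}.
\]
The next lemma replaces the lattice counting bound of \cite{ST}.

\begin{lem}\label{lem:count}
For $n\geq2$,
\begin{equation}\label{count1}
\sum_{j_1}\ \sum_{\lambda_{j_i}\leq N_i,\ i\geq2}c(\vec j)^2\lesssim\|c\|_{L^\infty}^2(N_2\cdots N_n)^d .
\end{equation}
If $n\geq3$, $N_1=N_2=L\geq2$ and $N_3\leq L$, then
\begin{equation}\label{count2}
\sum_{\lambda_{j_i}\leq N_i,\ |\Omega_1(\vec j)|\leq L}c(\vec j)^2\lesssim\frac{L\log L}{N_3^2}\,\|c\|_{L^\infty}^2(N_2\cdots N_n)^d .
\end{equation}
\end{lem}

\begin{proof}
For \eqref{count1}, use the Parseval identity in $j_1$ and (M1) in the other indices.

For \eqref{count2}, take $\varphi\in C_c^\infty(\R)$ with $\varphi\geq\mathbf 1_{[0,1]}$, and let $t_0$ be as in (M3). Take $\psi\in C_c^\infty((-t_0,t_0))$ with $\widehat\psi\geq\mathbf 1_{[-1,1]}$, for instance a multiple of the autocorrelation of a narrow bump function. Majorize the constraint on $j_3$ by $\varphi((\omega_{j_3}-1)/N_3^2)$, and the constraint on $\Omega_1$ by $\widehat\psi(\Omega_1/L)$. The sum is then at most
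\[
L\int_\R\psi(Lt)\iint_{\M\times\M}c(x)c(y)\prod_{i=1}^n\mathsf K_i(t,x,y)\,\dd x\,\dd y\,\dd t ,
\]
where $\mathsf K_3$ is the kernel of $U(\iota_3t)\varphi(-N_3^{-2}\Delta)$, and $\mathsf K_i$ is that of $U(\iota_it)\Pi_{N_i}$ for $i\neq3$. By (M1), $\mathsf K_1$ and $\mathsf K_2$ are $O(L^{d/2})$ in $L^2_{x,y}$, and $|\mathsf K_i|\lesssim N_i^d$. Since $|t|\leq t_0/N_3$ on the support of $\psi(Lt)$, (M3) gives $|\mathsf K_3|\lesssim\min(N_3^d,|t|^{-d/2})$. The integral of this function over $|t|\leq1$ is $O(N_3^{d-2}\log L)$.
\end{proof}

\subsection{Gaussian tools}
We recall some standard facts, see \cite{Ja}. If $G$ lies in the sum of the Wiener chaoses of order at most $n$, then
\begin{equation}\label{poinc}
\|G-\E G\|_2^2\leq\sum_j\big(\|\partial_{g_j}G\|_2^2+\|\partial_{\overline g_j}G\|_2^2\big)\leq n\|G\|_2^2 .
\end{equation}
The middle term is comparable to $\E\sup_{\|v\|_{H^s}\leq1}|\dd G(u)v|^2$. The adjoint of $\partial_{g_j}$ is $g_j-\partial_{\overline g_j}$. By duality, for finitely many $Y_j$ of order at most $n$,
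\begin{equation}\label{div}
\Big\|\sum_j(g_jY_j-\partial_{\overline g_j}Y_j)\Big\|_2^2\leq(n+1)\sum_j\|Y_j\|_2^2 .
\end{equation}
Write $g^{(+)}=g$ and $g^{(-)}=\overline g$, and let $g_{\vec j}$ be the Wick product of $g_{j_1}^{(\iota_1)},\dots,g_{j_n}^{(\iota_n)}$. Then
\begin{equation}\label{wick}
\Big\|\sum_{\vec j}b_{\vec j}\,g_{\vec j}\Big\|_2^2\leq n!\sum_{\vec j}|b_{\vec j}|^2,\qquad\cL_\nu g_{\vec j}=-i\Omega_\nu(\vec j)g_{\vec j}.
\end{equation}

A \emph{multiplier} is a function $\sT$ of $P$ with $\|\sT\|_{L^2\to L^2}\leq1$. By (M1), the Gaussian variable $\sT(\Pi_N-\Pi_{N/2})u(x)$ has variance $O(N^{-2\alpha})$. Integrating its moments in $x$ and using the Sobolev embedding, we obtain, for all $p<\infty$ and $\rho>0$,
\begin{equation}\label{field}
\big\|\|\sT(\Pi_N-\Pi_{N/2})u\|_{L^\infty}\big\|_p\lesssim_{p,\rho}N^{-\alpha+\rho}.
\end{equation}

From here to the end of Section~\ref{s:rest}, $d\in\{2,3\}$. We fix $\eta\in(0,\frac14)$ such that
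\begin{equation}\label{eta}
s>d-\tfrac12+\eta,\qquad\text{that is,}\qquad\alpha>\beta:=\tfrac{d-1}2+\eta .
\end{equation}
We also fix a small $\kappa>0$. Finitely many exponents of the form $C\kappa$, with $C=C(s,m)$, will appear, and we choose $\kappa$ so that all of them are at most $\eta/2$.

We write $Z\prec A$ if $\|Z\|_p\leq C_pA$ for every finite $p$, uniformly in $L$, $N$, the time variable and the multipliers involved. Such bounds can be multiplied, by the H\"older inequality. We call $Z$ \emph{negligible} if $Z\prec L^{-k}$ for every $k$. From \eqref{field} and (M1), for $1\leq K\leq L$ and $\nu\in\{1,s\}$,
\begin{equation}\label{basic}
\begin{gathered}
\|\sT u\|_{L^\infty}+\|u\|_{H^\beta}\prec1,\qquad\|\sT\Pi_K^\perp u\|_{L^\infty}\prec K^{-\alpha+\kappa},\\
\|\sT P^\nu\Pi_Ku\|_{L^\infty}\prec L^{2\nu-\beta},\qquad\|\Pi_Ku\|_{H^s}\prec L^{d/2}.
\end{gathered}
\end{equation}

The last tool is a substitute for the conservation of momentum.

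\begin{lem}\label{lem:sep}
Let $1\leq K\leq K_1$, $2K_1\leq K_2\leq L$ and $K\leq L^{-\kappa/2}K_2$. Let $W(x)$ be a fixed polynomial in $\Pi_Ku(x)$ and its conjugate. Then $\|\Pi_{K_2}^\perp W\Pi_{K_1}\|_{L^2\to L^2}$, $\|\Pi_{K_1}W\Pi_{K_2}^\perp\|_{L^2\to L^2}$ and $\|\Pi_{K_2}^\perp W\|_{L^2}$ are negligible.
\end{lem}

\begin{proof}
The Sobolev embedding and the Leibniz rule give $\|W\|_{C^k}\prec L^{C}K^k$, with $C$ independent of $k$. We have $(P-\omega_l)^k(We_l)=(\mathrm{ad}_P^kW)e_l$. In local coordinates, the iterated commutator $\mathrm{ad}_P^kW$ is a combination with smooth coefficients of operators $(\partial^{\mathbf a}W)\partial^{\mathbf b}$, where $|\mathbf b|\leq k$ and $|\mathbf a|+|\mathbf b|\leq2k$. Hence for $\lambda_l\leq K_1$,
\[
\|\Pi_{K_2}^\perp(We_l)\|_{L^2}\prec K_2^{-2k}L^C(KK_1)^k\leq L^{C-k\kappa/2}.
\]
Summing over the $O(L^d)$ values of $l$ gives the first claim. The second follows by taking adjoints, and the third is the case $l=0$.
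\end{proof}

\section{Construction of the modified energy}\label{s:decomp}

It suffices to prove Proposition~\ref{prop:energy} for large $L$, since for bounded $L$ we may take $r_L=0$. Set
\[
K=L^{1-\kappa},\qquad a=\Pi_Ku,\qquad b=\Pi_K^\perp u,\qquad J=\{j:\ L/8<\lambda_j\leq L\}.
\]
We have $\dd F(a)v=W^-v+W^+\overline v$, where
\[
W^-=W^-(a):=(m+1)|a|^{2m},\qquad W^+=W^+(a):=m|a|^{2m-2}a^2 .
\]
To a Hermitian matrix $\Gamma^-$ and a symmetric matrix $\Gamma^+$ indexed by $J$, we associate
\[
\cQ^-[\Gamma^-]=\sum_{j,k\in J}\Gamma^-_{jk}\big(\overline u_ju_k-\delta_{jk}\omega_j^{-s}\big),\qquad\cQ^+[\Gamma^+]=\Re\sum_{j,k\in J}\Gamma^+_{jk}\overline u_j\overline u_k .
\]
We use the normalized norm $|\Gamma|=L^{-2s}(\sum|\Gamma_{jk}|^2)^{1/2}$. Following \cite{Bri,ST}, we condition on low frequencies. If $\Gamma^\pm$ is a function of $\Pi_{L/8}u$, then \eqref{hyper} and \eqref{wick}, applied conditionally, give
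\begin{equation}\label{quad}
|\Gamma^\pm|\prec A\quad\Longrightarrow\quad\cQ^\pm[\Gamma^\pm]\prec A .
\end{equation}

\subsection{Decomposition of the potential energy}
We have $S_{L'}u=a+S_{L'}b$ for $L'\in\{L/2,L\}$. We expand $h_L-h_{L/2}$ in powers of $b$. The terms of degree zero cancel. The term of degree one is $2\Re\int F(a)(S_L-S_{L/2})\overline u$. It is negligible by Lemma~\ref{lem:sep}, since $S_L-S_{L/2}$ only involves frequencies larger than $L/4$. The term of degree two is
\[
\sum_{\lambda_j,\lambda_k>K}\theta_{jk}\Big(W^-_{jk}\overline u_ju_k+\Re\big(W^+_{jk}\overline u_j\overline u_k\big)\Big),\qquad\theta_{jk}=\chi\big(\tfrac{\lambda_j}L\big)\chi\big(\tfrac{\lambda_k}L\big)-\chi\big(\tfrac{2\lambda_j}L\big)\chi\big(\tfrac{2\lambda_k}L\big).
\]
Here $\theta_{jk}=0$ unless $L/4<\max(\lambda_j,\lambda_k)<L$. By Lemma~\ref{lem:sep} with $(K_1,K_2)=(L/8,L/4)$, the pairs $(j,k)\notin J^2$ have a negligible contribution. Therefore
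\begin{equation}\label{split}
h_L-h_{L/2}=f^{\rm neg}+f^0+\sum_\pm\cQ^\pm\big[(\theta_{jk}W^\pm_{jk})\big]+f^\sharp .
\end{equation}
In this formula $f^{\rm neg}$ is a negligible polynomial in $\Pi_Lu$, $f^\sharp$ collects the terms of degree at least three in $b$, and
\[
f^0=\int_\M c_LW^-,\qquad c_L=\sum_j\theta_{jj}\omega_j^{-s}e_j^2 .
\]

\subsection{The normal form}
We first treat the quadratic terms as if $a$ did not evolve. Let
\[
\Psi^\pm_{jk}=\frac{\omega_j^s\pm\omega_k^s}{\omega_j\pm\omega_k}=O(L^{2s-2}),
\]
with $\Psi^-_{jk}=0$ when $\omega_j=\omega_k$, and define
\[
\sB^\pm_{jk}=\theta_{jk}\Psi^\pm_{jk}W^\pm_{jk},\qquad\sC^\pm_{jk}=\theta_{jk}\big((\cL_sW^\pm)_{jk}-\Psi^\pm_{jk}(\cL_1W^\pm)_{jk}\big).
\]
The operator $\cL_\nu$ multiplies $\overline u_ju_k$ by $i(\omega_j^\nu-\omega_k^\nu)$, and $\overline u_j\overline u_k$ by $i(\omega_j^\nu+\omega_k^\nu)$. Hence
\begin{equation}\label{frozen}
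\cL_s\cQ^\pm\big[(\theta_{jk}W^\pm_{jk})\big]=\cL_1\cQ^\pm[\sB^\pm]+\cQ^\pm[\sC^\pm].
\end{equation}

What remains is averaged along the linear flow. Let $\varrho$ be the real even Schwartz function with $\int\varrho(t)\e^{it\xi}\dd t=\chi(\xi)$. Let $\mathsf k(t)=\int_{-\infty}^t\varrho-\mathbf 1_{t>0}$, which decays rapidly. For $\Theta>0$, set
\[
\cA_\Theta G(u)=\Theta\int_\R\varrho(\Theta t)G(U(t)u)\,\dd t,\qquad\cK_\Theta G(u)=\int_\R\mathsf k(\Theta t)G(U(t)u)\,\dd t .
\]
An integration by parts gives $G=\cL_1\cK_\Theta G+\cA_\Theta G$. If $\cL_1G=i\Omega G$, then $\cA_\Theta G=\chi(\Omega/\Theta)G$.

We take $\Theta_-=L$ and $\Theta_+=L^2/64$. Every monomial in $\cQ^+[\sC^+]$ has $|\Omega|\geq L^2/32-2mK^2\geq\Theta_+$, so $\cA_{\Theta_+}\cQ^+[\sC^+]=0$. Moreover $\cK_{\Theta_\pm}\cQ^\pm[\sC^\pm]=\cQ^\pm[\widetilde\sC^\pm]$, where
\[
\widetilde\sC^\pm_{jk}(a)=\int_\R\mathsf k(\Theta_\pm t)\,\e^{it(\omega_j\pm\omega_k)}\,\sC^\pm_{jk}(U(t)a)\,\dd t .
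\]
The matrix $\widetilde\sC^-$ is Hermitian and $\widetilde\sC^+$ is symmetric. With $\Gamma^\pm:=\sB^\pm+\widetilde\sC^\pm$, we define
\begin{align}
r_L&=r^-+r^++r^\sharp,\qquad r^\pm=\cQ^\pm[\Gamma^\pm],\qquad r^\sharp=\cK_L\cL_sf^\sharp,\label{defr}\\
\widetilde q_L&=\cL_sf^{\rm neg}+\cL_sf^0+\cA_L\cQ^-[\sC^-]+\cA_L\cL_sf^\sharp .\label{defq}
\end{align}
By \eqref{split} and \eqref{frozen}, $q_L=\cL_1r_L+\widetilde q_L$.

\begin{lem}\label{lem:sizes}
We have
\[
|\sB^\pm|\prec L^{-\frac12},\qquad|\widetilde\sC^-|\prec L^{-\frac12-\eta},\qquad|\widetilde\sC^+|\prec L^{-\frac32-\eta},\qquad r^\pm\prec L^{-\frac12}.
\]
If $w=\Pi_Kw$ is random and $\|w\|_{H^\beta}\prec1$, then $|\dd\Gamma^\pm(a)w|\prec L^{-1/2}$.
\end{lem}

\begin{proof}
Up to conjugates, $\cL_\nu W^\pm$ is a sum of products of $2m-1$ factors $a$ and one factor $P^\nu a$. By \eqref{basic}, $\|W^\pm\|_{L^\infty}\prec1$ and $\|\cL_\nu W^\pm\|_{L^2}\prec L^{2\nu-\beta}$, also when $a$ is replaced by $U(t)a$. Lemma~\ref{lem:matrix} gives
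\[
|\sB^\pm|\prec L^{\frac d2-2}\leq L^{-\frac12},\qquad|\sC^\pm(U(t)a)|\prec L^{\frac d2-\beta}=L^{\frac12-\eta}.
\]
The time integral gains $\Theta_\pm^{-1}$, and the bound on $r^\pm$ follows from \eqref{quad}.

In $\dd\Gamma^\pm(a)w$, one factor $a$ is replaced by $w$. We put this factor in $L^2$ and the others in $L^\infty$. Since $\|P^\nu U(t)w\|_{L^2}\leq L^{2\nu-\beta}\|w\|_{H^\beta}$, the same bounds hold.
\end{proof}

\section{Energy estimate I: the first generation}\label{s:first}

\begin{prop}\label{prop:I}
We have $\|\widetilde q_L\|_2\lesssim L^{-\eta/3}$.
\end{prop}

\begin{proof}
The term $\cL_sf^{\rm neg}$ in \eqref{defq} is negligible by \eqref{Lnu}.

\smallskip\noindent$\bullet$ \textbf{Estimate of $\cL_sf^0$.}
We have $\cL_sf^0=2\Im\sum_jg_jY_j$ with $Y_j=\lambda_j^s\partial_{u_j}f^0$. The quantity $\partial_{\overline g_j}Y_j=\partial_{\overline u_j}\partial_{u_j}f^0$ is real, so we may subtract it and apply \eqref{div}. By (M2), $\|c_L\|_{C^k}\lesssim_kL^{-2\alpha}$. Using (M4), \eqref{basic} and \eqref{eta}, we get
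\[
\|\cL_sf^0\|_2\lesssim\big\|\|c_L|a|^{2m-2}a\|_{H^s}\big\|_2\lesssim L^{\frac d2-2\alpha}\leq L^{-2\eta}.
\]

\smallskip\noindent$\bullet$ \textbf{Estimate of $\cA_L\cQ^-[\sC^-]$.}
By the Wick formula, $W^-(x)$ is a sum of Wick powers of $a(x),\overline a(x)$. Their coefficients $c(x)$ are multiples of powers of $\E|a(x)|^2\lesssim1$. Since $a$ is independent of $(g_j)_{j\in J}$, the term under study is a finite sum of expressions
\[
-i\sum_{\vec j}\chi\Big(\frac{\Omega_1(\vec j)}L\Big)\theta_{j_1j_2}\Big[\sum_{i\geq3}\iota_i\big(\omega_{j_i}^s-\Psi^-_{j_1j_2}\omega_{j_i}\big)\Big]c(\vec j)\Big(\prod_{i=1}^n\lambda_{j_i}^{-s}\Big)g_{\vec j},
\]
where $j_1,j_2\in J$ and $\lambda_{j_i}\leq K$ for $i\geq3$. The expression vanishes if $n=2$. Otherwise we split it into blocks $N_i/2<\lambda_{j_i}\leq N_i$, $i\geq3$, and we may assume that $N_3$ is the largest of these $N_i$. The bracket is then $O(L^{2s-2}N_3^2)$. By \eqref{wick} and Lemma~\ref{lem:count}, the square of the $L^2(\dd\mu)$ norm is bounded by a constant times
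\[
\sum_{N_3,\dots,N_n\leq L}\frac{L^{d-4}N_3^4}{(N_3\cdots N_n)^{2\alpha}}\min\Big(1,\frac{L\log L}{N_3^2}\Big)\lesssim\sum_{N_3\leq L}L^{d-4}N_3^{5-d-2\eta}\min\Big(1,\frac{L\log L}{N_3^2}\Big).
\]
The range $N_3\leq L^{1/2}$ contributes $O(L^{\frac{d-3}2-\eta})$. For $N_3>L^{1/2}$ the summand is at most $(N_3/L)^{3-d}N_3^{-2\eta}\log L$. Since $d\leq3$, the total is $O(L^{-\eta}\log L)$.

\smallskip\noindent$\bullet$ \textbf{Estimate of $\cA_L\cL_sf^\sharp$.}
We apply the Wick formula to the independent variables $a(x)$ and $S_{L'}b(x)$, $L'\in\{L/2,L\}$. By \eqref{wick}, we have to bound finitely many sums
\begin{equation}\label{sumsharp}
\sum_{\lambda_{j_i}\leq L,\ |\Omega_1(\vec j)|\leq L}\Omega_s(\vec j)^2\,c(\vec j)^2\prod_{i=1}^n\lambda_{j_i}^{-2s}.
\end{equation}
Here $n$ is even, $n\geq2$ because $\cL_s$ kills constants, and $c$ is a product of powers of $\E|a(x)|^2\lesssim1$ and $\E|S_{L'}b(x)|^2\lesssim K^{-2\alpha}$.

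If no pair of factors $b$ is contracted, three of the indices, say $j_1,j_2,j_3$, are further restricted to $\lambda_{j_i}>K$. We use $|\Omega_s|\lesssim L^{2s}$ and \eqref{count2} with $N_3=L$, and we sum dyadically in the other indices. This gives the bound $L^{4s}K^{-6s}L^{2d-1}\log L$.

If such a pair is contracted, then $\|c\|_{L^\infty}\lesssim K^{-2\alpha}$. We may assume that $\lambda_{j_1}\geq\lambda_{j_2}\geq\cdots$. The condition $|\Omega_1|\leq L$ yields $\lambda_{j_1}^2\leq L+n\lambda_{j_2}^2\lesssim L\lambda_{j_2}$. Hence $\Omega_s^2\lambda_{j_1}^{-2s}\lesssim\lambda_{j_1}^{2s}\lesssim L^{2s-1}\lambda_{j_2}$. By \eqref{count1} and $2\alpha>1$, the sum \eqref{sumsharp} is $O(K^{-4\alpha}L^{2s-1})$.

Both bounds are $O(L^{2d-1-2s+C\kappa})=O(L^{-\eta})$, by \eqref{eta}.
\end{proof}

\section{Energy estimate II: pairings in the second generation}\label{s:pairing}

\begin{prop}\label{prop:II}
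Uniformly in $N\geq L$, we have $\dd r^\pm\cdot X_N\prec L^{-\eta/2}$.
\end{prop}

\begin{proof}
\underline{Step 1: Reduction of the vector field.}
Let $\Pi_J=\Pi_L-\Pi_{L/8}$. The polynomials $r^\pm$ only depend on $(\Pi_K+\Pi_J)u$. Split $b=b_1+b_2$ with $b_1=\Pi_{L/16}b$, so that $S_Nu=a+b_1+S_Nb_2$. We claim that
\begin{equation}\label{Xred}
(\Pi_K+\Pi_J)X_N(u)=w+y+Y,\qquad\|Y\|_{H^s}\prec L^{\frac12-\frac\eta2},
\end{equation}
where
\[
w=-i\Pi_K\big(F(a)+W^-b_1+W^+\overline b_1\big),\qquad y=-i\Pi_JS_N\big(W^-S_Nb_2+W^+S_N\overline b_2\big).
\]
Indeed, expand $F(a+S_Nb)$ in $S_Nb$. By \eqref{basic}, the terms of degree at least two are $\prec L^{-2\alpha+C\kappa}$ in $L^2(\M)$. Their projections are therefore $\prec L^{s-2\alpha+C\kappa}$ in $H^s$, and $s-2\alpha=d-s<\frac12-\eta$. The other terms in $Y$ contain $\Pi_{L/8}^\perp F(a)$, $\Pi_{L/8}^\perp W^\pm\Pi_{L/16}$ or $\Pi_KW^\pm\Pi_{L/16}^\perp$. They are negligible by Lemma~\ref{lem:sep}. This proves \eqref{Xred}.

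By Lemma~\ref{lem:sizes}, \eqref{poinc} and \eqref{hyper}, we have $\sup_{\|v\|_{H^s}\leq1}|\dd r^\pm(u)v|\prec L^{-1/2}$. Hence $\dd r^\pm\cdot Y\prec L^{-\eta/2}$.

Let $\mathcal F$ be the $\sigma$-algebra generated by $\Pi_{L/16}u$. The field $w$ is $\mathcal F$-measurable, and $\|w\|_{H^\beta}\prec1$ by (M4) and \eqref{basic}. Lemma~\ref{lem:sizes} and \eqref{quad} give
\[
\dd r^\pm\cdot w=\cQ^\pm[\dd\Gamma^\pm(a)w]\prec L^{-1/2}.
\]
It remains to estimate
\[
Z^-:=\dd r^-\cdot y=2\Re\sum_{j,k\in J}\Gamma^-_{jk}\overline u_jy_k,\qquad Z^+:=\dd r^+\cdot y=2\Re\sum_{j,k\in J}\Gamma^+_{jk}\overline u_j\overline y_k .
\]

\smallskip\noindent\underline{Step 2: The unpaired part.}
Conditionally on $\mathcal F$, $Z^\pm$ is a quadratic form in the variables $g_l,\overline g_l$ with $\lambda_l>L/16$. Its matrix is obtained by composing $\Gamma^\pm$ with operators of norm at most $\|W^-\|_{L^\infty}+\|W^+\|_{L^\infty}$ and with two diagonal matrices of norm $O(L^{-s})$. Its Hilbert--Schmidt norm is thus $\prec L^{-1/2}$. By \eqref{wick} and \eqref{hyper},
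\[
Z^\pm-\E[Z^\pm|\mathcal F]\prec L^{-1/2}.
\]

\smallskip\noindent\underline{Step 3: The pairing and its cancellation.}
Set $\chi_j=\chi(\lambda_j/N)$. For $j,k\in J$,
\[
\E[\overline u_jy_k|\mathcal F]=-i\chi_j\chi_k\omega_j^{-s}W^-_{jk},\qquad\E[\overline u_j\overline y_k|\mathcal F]=i\chi_j\chi_k\omega_j^{-s}\overline{W^+_{jk}} .
\]
Since $W^-_{jk}$ is real, we obtain
\begin{equation}\label{pair}
\E[Z^\pm|\mathcal F]=\mp2\Im\sum_{j,k\in J}\chi_j\chi_k\,\omega_j^{-s}\big(\sB^\pm_{jk}+\widetilde\sC^\pm_{jk}\big)\overline{W^\pm_{jk}} .
\end{equation}
In absolute value, the sum involving $\sB^\pm$ can only be bounded by $L^{d-2}$, which is not small. However,
\[
\sB^\pm_{jk}\overline{W^\pm_{jk}}=\theta_{jk}\Psi^\pm_{jk}|W^\pm_{jk}|^2\in\R ,
\]
so this sum does not contribute to \eqref{pair}. This is the form taken on a manifold by the cancellation found in \cite[Section 7]{ST}.

By the Cauchy--Schwarz inequality and Lemmas~\ref{lem:matrix} and \ref{lem:sizes}, the contribution of $\widetilde\sC^+$ is at most
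\[
C|\widetilde\sC^+|\,L^{\frac d2}\|W^+\|_{L^2}\prec L^{\frac{d-3}2-\eta}\leq L^{-\eta}.
\]
Finally, $\Im\widetilde\sC^-$ is antisymmetric and $(W^-_{jk})$ is real symmetric. The contribution of $\widetilde\sC^-$ therefore equals
\[
\sum_{j,k\in J}\chi_j\chi_k\big(\omega_j^{-s}-\omega_k^{-s}\big)\big(\Im\widetilde\sC^-_{jk}\big)W^-_{jk}.
\]
We have $|\omega_j^{-s}-\omega_k^{-s}|\lesssim L^{-2s-2}|\omega_j-\omega_k|$. By the second bound of Lemma~\ref{lem:matrix}, the last sum is at most $C|\widetilde\sC^-|L^{\frac d2-1}\|\nabla W^-\|_{L^2}$. Since
\[
\|\nabla W^-\|_{L^2}\lesssim\|a\|_{L^\infty}^{2m-1}L^{\frac{3-d}2}\|a\|_{H^{(d-1)/2}}\prec L^{\frac{3-d}2},
\]
it is $\prec L^{-\frac12-\eta}L^{\frac12}=L^{-\eta}$.
\end{proof}

\section{Energy estimate III: terms with three high frequencies}\label{s:rest}

\begin{prop}\label{prop:III}
Uniformly in $N\geq L$, we have $\|r^\sharp\|_2+\|\dd r^\sharp\cdot X_N\|_2\lesssim L^{-\eta}$.
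\end{prop}

\begin{proof}
For each $t$, $(\cL_sf^\sharp)(U(t)u)$ is a linear combination of $O(1)$ terms $L^{2s}I(u,\dots,u)$ with bounded coefficients, where
\[
I(v_1,\dots,v_{2m+2})=\int_\M\prod_{i=1}^{2m+2}(\sT_iv_i)^{(\iota_i)} .
\]
Here the $\sT_i=\sT_i\Pi_L$ are multipliers, and $\sT_i=\sT_i\Pi_K^\perp$ for $i=1,2,3$. The time integral in $\cK_L$ gains $L^{-1}$. It is thus enough to prove
\begin{equation}\label{Igoal}
\|I(v_1,\dots,v_{2m+2})\|_2\lesssim L^{1-2s-\eta}
\end{equation}
when all the $v_i$ equal $u$, except for at most one which equals $X_N(u)$.

Let $K'=L^{1-2\kappa}$, $a'=\Pi_{K'}u$ and $b'=u-a'$. We substitute $u=a'+b'$ and $X_N(u)=-iS_NF(a'+S_Nb')$, and expand in monomials. By \eqref{basic}, each factor $a'$ is $\prec1$ in $L^\infty$ and each factor $b'$ is $\prec L^{-\alpha+C\kappa}$, whatever multiplier acts on it. We sort the terms by their total degree in $b'$.

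\smallskip\noindent$\bullet$ \textbf{Degree at most two.} One of the first three arguments is $a'$ or $-iS_NF(a')$. In the first case the term vanishes. In the second it is negligible, since $\|\Pi_K^\perp F(a')\|_{L^2}$ is negligible by Lemma~\ref{lem:sep}.

\smallskip\noindent$\bullet$ \textbf{Degree at least four.} We put the argument coming from $X_N$, if any, in $L^2$, where $\sT_iS_N$ is a contraction. We then put all the factors $a',b'$ in $L^\infty$. The term is $\prec L^{-4\alpha+C\kappa}$, and $-4\alpha=2(d-s)-2s<1-2s-2\eta$.

\smallskip\noindent$\bullet$ \textbf{Degree three.} The term is odd in $b'$, so its conditional expectation given $a'$ vanishes. We apply the first inequality of \eqref{poinc} conditionally on $a'$. Differentiation replaces one factor $b'$ by a function $v=\Pi_{K'}^\perp v$ with $\|v\|_{H^s}\leq1$, so that $\|v\|_{L^2}\leq K'^{-s}$. We put in $L^2$ the argument containing $v$ and the argument coming from $X_N$, which may be the same. All the remaining factors $a',b'$ go in $L^\infty$. The resulting bound is $L^{-s-2\alpha+C\kappa}$, and $-s-2\alpha=(d-s)-2s<\frac12-2s$.

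This proves \eqref{Igoal}.
\end{proof}

Lemma~\ref{lem:sizes} and Propositions~\ref{prop:I}, \ref{prop:II} and \ref{prop:III} give Proposition~\ref{prop:energy} with $\epsilon=\eta/3$.

\section{Singularity in dimensions four and higher}\label{s:sing}

In this section $d\geq4$ and $z=\pm1$. We denote by $|\pi\wedge\pi'|$ the mass of the minimum of two measures, which vanishes exactly when they are mutually singular. Coe and Tolomeo \cite{CT} introduced the idea that singularity outside a countable set of times can be deduced from a short time analysis. We implement it through the following statement.

\begin{prop}\label{prop:overlap}
We have $|\mu^t\wedge\mu|\to0$ as $t\to0^+$.
\end{prop}

\begin{proof}
Here $L=t^{-1/2}$, which need not be dyadic. By (M1) there is a measure $\dd\mathrm w=c_dx^{\frac d2-1}\dd x$, with $c_d>0$, such that for every $\varphi\in C_c((0,\infty);\C)$,
\begin{equation}\label{weyl}
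L^{-d}\sum_j\varphi(t\omega_j)e_j^2\longrightarrow\int\varphi\,\dd\mathrm w\qquad\text{uniformly on }\M.
\end{equation}
Fix such a $\varphi$, and define
\[
\mathfrak b_t(u,v)=L^{-\frac d2}\sum_j\varphi(t\omega_j)\,\omega_j^su_jv_j,\qquad G_t(u)=\mathfrak b_t(u,u)=L^{-\frac d2}\sum_j\varphi(t\omega_j)g_j^2 .
\]
Then $\|G_t\|_2^2\to2\operatorname{vol}(\M)\int|\varphi|^2\dd\mathrm w$. We claim that, in $\mu$-probability,
\begin{equation}\label{shift}
L^{2-\frac d2}\big(G_t(U(-t)\Phi(t)u)-G_t(u)\big)\longrightarrow z\,\ell(\varphi)\,\mathcal V(u),
\end{equation}
where
\[
\ell(\varphi)=\int\varphi(x)\frac{1-\e^{2ix}}x\,\dd\mathrm w(x),\qquad\mathcal V(u)=\int_\M W^+(u)=m\int_\M|u|^{2m-2}u^2 .
\]

\smallskip\noindent\underline{Step 1: Proof of \eqref{shift}.}
Let $v=-iz\int_0^tU(-\tau)F(U(\tau)u)\,\dd\tau$. By \eqref{field} and the Markov inequality, the hypotheses of Lemma~\ref{lem:picard} hold with probability $1-O(R^{-1})$, uniformly in $t$. When they hold, $U(-t)\Phi(t)u-u$ is $O_R(t)$ in $H^\sigma$ and differs from $v$ by $O_R(t^{3/2})$. Since $\sigma>\alpha-\frac14$, the form $\mathfrak b_t$ has norm $O(L^{(d+1)/2})$ on $H^\sigma$. Hence
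\[
G_t(U(-t)\Phi(t)u)-G_t(u)=2\mathfrak b_t(u,v)+O_R\big(L^{\frac d2-\frac52}\big).
\]
Write $2\mathfrak b_t(u,v)=\sum_jg_jY_j$ with $Y_j=2L^{-d/2}\varphi(t\omega_j)\lambda_j^sv_j$. By \eqref{div}, (M4) and \eqref{field},
\[
\Big\|\sum_j(g_jY_j-\partial_{\overline g_j}Y_j)\Big\|_2\lesssim L^{\alpha-\sigma}\big\|\|v\|_{H^\sigma}\big\|_2\lesssim L^{\frac14}t\longrightarrow0 .
\]
Since $\partial_{\overline u_j}v_j=-iz\int_0^t\e^{2i\tau\omega_j}\int_\M W^+(U(\tau)u)e_j^2\,\dd\tau$, we have
\[
L^{2-\frac d2}\sum_j\partial_{\overline g_j}Y_j=-2iz\int_0^1\!\!\int_\M W^+(U(t\tau)u)\,\Big(L^{-d}\sum_j\varphi(t\omega_j)\e^{2i\tau t\omega_j}e_j^2\Big)\,\dd\tau .
\]
For each $\tau$, $W^+(U(t\tau)u)\to W^+(u)$ in $L^1(\dd\mu\otimes\dd x)$. By \eqref{weyl} and dominated convergence, the right hand side tends in $L^1(\dd\mu)$ to
\[
-2iz\,\mathcal V(u)\int_0^1\!\!\int\varphi(x)\e^{2i\tau x}\,\dd\mathrm w(x)\,\dd\tau=z\,\ell(\varphi)\mathcal V(u).
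\]

\smallskip\noindent\underline{Step 2: Conclusion.}
Since $d\geq4$, we have $\int_0^\infty|1-\e^{2ix}|^2x^{\frac d2-3}\dd x=\infty$. Thus $\ell$ is unbounded on $L^2(\dd\mathrm w)$. Given $\Lambda>1$, choose $\varphi$ such that $|\ell(\varphi)|\geq\Lambda^2$ and $\|G_t\|_2\leq1$ for small $t$.

Let $E_t=\{u:|G_t(U(-t)u)|\leq\Lambda\}$. Since $U(-t)$ preserves $\mu$, we have $\mu(E_t^c)\leq\Lambda^{-2}$. If $\Phi(t)u\in E_t$ and $|G_t(u)|\leq\Lambda$, the left hand side of \eqref{shift} has modulus at most $2\Lambda$. Therefore
\[
\limsup_{t\to0^+}|\mu^t\wedge\mu|\leq\limsup_{t\to0^+}\big(\mu(E_t^c)+\mu^t(E_t)\big)\leq2\Lambda^{-2}+\mu\{|\mathcal V|\leq3/\Lambda\}.
\]
As a polynomial in $(g_0,\overline g_0)$, $\mathcal V$ has as leading term a nonzero constant times $g_0^{m+1}\overline g_0^{\,m-1}$. Hence $\mathcal V\neq0$ almost surely, and we conclude by letting $\Lambda\to\infty$.
\end{proof}

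\begin{proof}[Proof of Theorem~\ref{thm:sing}]
By complex conjugation, it suffices to consider positive times. For $0<t'<t$, the measure $\mu^t\wedge\mu^{t'}$ is carried by $\cO_{-t'}$. Its image under $\Phi(-t')$ is dominated by both $\mu^{t-t'}$ and $\mu$. Thus
\begin{equation}\label{push}
|\mu^t\wedge\mu^{t'}|\leq|\mu^{t-t'}\wedge\mu| .
\end{equation}
Write $\mu^t\wedge\mu=f_t\mu$, and suppose that $f_t\neq0$ for uncountably many $t>0$. Then for some $c>0$ we have $\|f_t\|_1\geq2c$ for uncountably many $t$. Since $\R\times L^1(\dd\mu)$ is separable, there are pairs $t'<t$ of such times with $t-t'$ arbitrarily small and $\|f_t-f_{t'}\|_1\leq c$. For these pairs, $|\mu^t\wedge\mu^{t'}|\geq\|\min(f_t,f_{t'})\|_1\geq c$. This contradicts \eqref{push} and Proposition~\ref{prop:overlap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
Let $\pi$ be an invariant probability measure. Choose $0<t_1<t_2<\cdots$ whose differences avoid the exceptional set of Theorem~\ref{thm:sing}. The measures $\Phi(t_k)_*(\pi\wedge\mu)$ all have mass $|\pi\wedge\mu|$, and the $k$-th one is dominated by $\pi\wedge\mu^{t_k}$. By \eqref{push} they are mutually singular, so their sum is dominated by $\pi$. This forces $|\pi\wedge\mu|=0$.
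\end{proof}

\appendix
\section{Short time approximations}

\subsection{Ingredients of the local theory}
We use the Strichartz estimate of \cite[Theorem 1]{BGT}:
\[
\|U(t)v\|_{L^p([0,1];L^q)}\lesssim\|v\|_{H^{1/p}},\qquad\tfrac2p+\tfrac dq=\tfrac d2,\quad p\geq2,\quad q<\infty .
\]
Choose $p_0>2m$ and $\sigma_0\in(\sigma-1,\sigma)$ with $\sigma_0>\frac d2-\frac1{p_0}$. For $\rho\in\{\sigma_0,\sigma\}$ and $T\leq1$, let
\[
Y_T^\rho=C([0,T];H^\rho)\cap L^{p_0}([0,T];L^\infty).
\]
The Strichartz estimate, the Sobolev embedding and the Minkowski inequality give
\begin{equation}\label{A1}
\Big\|U(t)v+\int_0^tU(t-\tau)f(\tau)\,\dd\tau\Big\|_{Y_T^\rho}\lesssim\|v\|_{H^\rho}+\|f\|_{L^1_TH^\rho}.
\end{equation}
With $\vartheta=1-\frac{2m}{p_0}>0$, (M4) and the H\"older inequality give
\begin{equation}\label{A2}
\Big\|\prod_{i=1}^{2m+1}v_i\Big\|_{L^1_TH^\rho}\lesssim\sum_i\|v_i\|_{L^\infty_TH^\rho}\prod_{k\neq i}\|v_k\|_{L_T^{2m}L^\infty}\lesssim T^\vartheta\prod_i\|v_i\|_{Y_T^\rho}.
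\end{equation}
By (M2), the operators $S_N$ are uniformly bounded on $Y^\rho_T$. We set $S_\infty=\mathrm{Id}$.

\subsection{Convergence and analyticity}
\begin{proof}[Proof of Proposition~\ref{prop:approx}]
For complex $z$ with $|z|\leq2$, and $N\leq\infty$, consider the system
\begin{align*}
i\partial_tv&=Pv+zS_N\big((S_Nv)^{m+1}(S_N\widetilde v)^m\big),&v(0)&=u,\\
-i\partial_t\widetilde v&=P\widetilde v+zS_N\big((S_N\widetilde v)^{m+1}(S_Nv)^m\big),&\widetilde v(0)&=\overline u .
\end{align*}
By \eqref{A1} and \eqref{A2}, for $T=T(R)$ small its Duhamel map is a contraction on a ball of radius $CR$ in $Y_T^\sigma\times Y_T^\sigma$, uniformly in $z$, $N$ and $u\in\cB_R$. The Picard iterates are polynomials in $z$ and converge uniformly, so the solution is holomorphic in $z$. For real $z$ we have $\widetilde v=\overline v$ and $v(t)=\Phi_N^z(t)u$. Thus $\sum_{\lambda_j\leq N}\omega_j^s(v_j(t)\widetilde v_j(t)-|u_j|^2)$ is the extension required in (ii).

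For (i), let $v^N=\Phi_N^z(\cdot)u$ and $v=\Phi^z(\cdot)u$. By \eqref{A2}, $F(v)$ is bounded in $L^1_TH^\sigma$. Applying $1-S_N$ to the Duhamel formula for $v$, we get
\[
\|(1-S_N)F(v)\|_{L^1_TH^{\sigma_0}}+\|(1-S_N)v\|_{Y_T^{\sigma_0}}\leq C_RN^{\sigma_0-\sigma}.
\]
Now write $S_NF(S_Nv^N)-F(v)=S_N(F(S_Nv^N)-F(v))-(1-S_N)F(v)$. Then \eqref{A1} and \eqref{A2} yield
\[
\|v^N-v\|_{Y_T^{\sigma_0}}\leq CT^\vartheta R^{2m}\|v^N-v\|_{Y_T^{\sigma_0}}+C_RN^{\sigma_0-\sigma}.
\]
After decreasing $T(R)$, this gives (i) with $\epsilon_1=\sigma-\sigma_0$.
\end{proof}

\begin{lem}\label{lem:picard}
Let $t>0$ be small in terms of $R$. Assume that $u\in\cB_R$ and $\int_0^t\|U(\tau)u\|_{L^\infty}^{2m}\dd\tau\leq Rt$. Then $\|\Phi(t)u-U(t)u\|_{H^\sigma}\leq C_Rt$, and
\[
\Big\|U(-t)\Phi(t)u-u+iz\int_0^tU(-\tau)F(U(\tau)u)\,\dd\tau\Big\|_{H^\sigma}\leq C_Rt^{3/2}.
\]
\end{lem}

\begin{proof}
Let $w(\tau)=\Phi(\tau)u-U(\tau)u$. By the previous proof, $\|w\|_{Y_t^\sigma}\leq C_R$. By \eqref{A1} and \eqref{A2},
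\[
\|w\|_{Y_t^\sigma}\leq C_R\|U(\cdot)u+w\|^{2m}_{L_t^{2m}L^\infty}\leq C_R\big(t+t^\vartheta\|w\|_{Y_t^\sigma}^{2m}\big).
\]
For small $t$ the last term can be absorbed, and $\|w\|_{Y_t^\sigma}\leq C_Rt$.

The difference $F(Uu+w)-F(Uu)$ is a sum of products of $2m+1$ factors, at least one of which is $w$ or $\overline w$. Each factor is $O_R(1)$ in $L^\infty_tH^\sigma$ and $O_R(t^{1/2m})$ in $L_t^{2m}L^\infty$, while $w$ is $O_R(t)$ in both norms. By \eqref{A2}, the difference is $O_R(t^{2-1/2m})=O_R(t^{3/2})$ in $L^1_tH^\sigma$. The Duhamel formula concludes the proof.
\end{proof}

\end{document}
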